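# The cohomology of generalized affine Springer fibers and the Langlands dual group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chi's conjecture describes the top homology of a generalized affine Springer fiber, modulo the centralizer, in terms of the Langlands dual group. We give a description in all degrees. It holds for every coweight and every compact regular semisimple element $\gamma$ of a complex loop group, in particular for every elliptic element. The answer is an Ext group on the dual Steinberg variety, determined by the braid of $\gamma$. The proof uses difference equations with small step to construct a homotopy equivalence with a variety of Stokes data.

## Introduction

### 0.1. Background and motivation

Let $G$ be a connected semisimple group over $\mathbb C$. Put $F=\mathbb C((t))$, $K=G(\mathbb C[[t]])$ and $\mathrm{Gr}=G(F)/K$. A regular semisimple element $\gamma\in G(F)$ and a dominant coweight $\lambda$ define the varieties
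$$X_\gamma^\lambda=\{gK\mid g^{-1}\gamma g\in Kt^\lambda K\},\qquad X_\gamma^{\le\lambda}=\bigcup_{\mu\le\lambda}X_\gamma^\mu$$
of Kottwitz and Viehmann [KV]. Let $\mathcal S_\lambda=\mathrm{IC}_\lambda[-\langle2\rho,\lambda\rangle]$ be the intersection complex of the Schubert variety $\mathrm{Gr}^{\le\lambda}$. The map $g\mapsto g^{-1}\gamma gK$ pulls it back to $X_\gamma^{\le\lambda}$. The cohomology of this pull-back is the geometric counterpart of the orbital integrals of a spherical Hecke function.

Bouthier and Chi [BC], [C2] proved that a nonempty $X_\gamma^\lambda$ has dimension
$$d_{\gamma,\lambda}=\langle\rho,\lambda\rangle+\tfrac12\big(d(\gamma)-c(\gamma)\big).$$
Here $d(\gamma)$ is the discriminant valuation, and $c(\gamma)$ is the rank of $G$ minus the split rank of the torus $T_\gamma=G_\gamma^\circ$. Chi [C1] conjectured that the centralizer orbits on irreducible components are counted by a weight multiplicity of the representation $V_\lambda$ of the dual group $\hat G$, and proved this for split $\gamma$. Wang [Wa] proved the conjecture in large positive characteristic by global methods. He [He] treated integral Newton points by local methods.

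These results concern the top degree. We show that the dual group governs all degrees.

### 0.2. Main results

Call $\gamma$ *compact* if some power of it is topologically unipotent. Every elliptic element is compact.

The eigenvalues of $\gamma$ trace out a conjugacy class $\beta$ in the extended affine braid group. Let $\Delta_\beta$ be the corresponding invertible object of the affine Hecke category, $\mathbf 1$ the unit, and $\mathsf Z_\lambda$ Gaitsgory's central sheaf. Under Bezrukavnikov's equivalence, $\Delta_\beta$ becomes a coherent complex $\mathcal K_\beta$ on the derived Steinberg variety $\mathrm{St}$ of $\hat G$. Define representations of $\hat G$ by
$$\mathbf H^i_\gamma=\operatorname{Ext}^i_{\mathrm{St}}(\mathcal O_{\mathrm{diag}},\mathcal K_\beta).$$

The group $T_\gamma(F)$ is the product of a contractible group and an abelian Lie group $\Gamma$, which is finite if $\gamma$ is elliptic (§2.3). Write $H^\Gamma_j(X,\mathcal S)=H_\Gamma^{-j}(X,\mathbb D_X\mathcal S)$ for equivariant Borel–Moore homology. For elliptic $\gamma$ this is the dual of $H^j(X,\mathcal S)^{T_\gamma(F)}$.

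**Theorem A.** *Let $\gamma$ be compact and regular semisimple. For all $\lambda$ and $i$,*
$$H^\Gamma_{2d_{\gamma,\lambda}-i}(X_\gamma^{\le\lambda},\mathcal S_\lambda)\;\cong\;\operatorname{Ext}^i(\mathbf 1,\mathsf Z_\lambda*\Delta_\beta)\;\cong\;(V_\lambda\otimes\mathbf H_\gamma^i)^{\hat G}.$$

Thus one graded $\hat G$-module, depending only on the braid of $\gamma$, gives the homology for all $\lambda$ at once. For $i=0$ the dimension of the left side is the number of $T_\gamma(F)$-orbits on the top-dimensional components of $X_\gamma^\lambda$, the subject of Chi's conjecture. A closed formula for Euler characteristics follows in Corollary 5.3.1.

Theorem A comes from a statement about spaces. In §3.1 we define an affine variety $Y$ with an action of a maximal torus $T$. Its points consist of a rational map $P:\mathbb P^1\to G$ with poles of type $\le\lambda$, and of matrices $S_j$ satisfying
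$$P(\infty)S_1\cdots S_n\dot w=1.$$

**Theorem B.** *For compact regular semisimple $\gamma$ there is a homotopy equivalence $[\Gamma\backslash X_\gamma^{\le\lambda}]\simeq[Y/T]$. For every $K$-equivariant constructible complex $\mathcal S$ on $\mathrm{Gr}^{\le\lambda}$,*
$$H^*_\Gamma(X_\gamma^{\le\lambda},\mathcal S)\cong H_T^*(Y,\mathcal S).$$

To prove this we regard a conjugate $A(t)$ of $\gamma$ as the coefficient of a difference equation with small step $\hbar$. Then $P$ is its connection matrix in the sense of Birkhoff [Bi], and the $S_j$ are its Stokes matrices.

For $\lambda=0$, $Y$ is a braid variety. The idea of comparing affine Springer fibers of Lie algebras with braid varieties comes from Shende–Treumann–Zaslow [STZ], Trinh [Tr] and, for homogeneous elements, Bezrukavnikov–Boixeda Alvarez–McBreen–Yun [BBMY]. Braids of algebraic loops are studied in [JKLT]. Gorsky–Kivinen–Oblomkov [GKO] attach sheaves on the dual side to affine Springer fibers by a different construction.

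Nonabelian Hodge theory and Stokes structures for difference modules are developed in [Mo] and [Sh]. We do not use these results. Our §4.2 adapts the complex WKB method of Buslaev, Fedotov and Klopp [BF], [FK]. The use of loop group factorization as a Dirichlet problem follows Donaldson [Do].

*Remark.* Every regular semisimple element is elliptic in a Levi subgroup, and questions about dimensions, components and orbital integrals are usually reduced to that case. We expect Theorem A to hold as stated for non-compact $\gamma$, but we do not prove this (see §5.4). The equivalence in Theorem B is transcendental, and we make no claim about Hodge structures.

### 0.3. Organization of the article

Section 1 recalls the affine Hecke category. In §2 we replace $[\Gamma\backslash X_\gamma^{\le\lambda}]$ by a compact set of holomorphic maps. In §3 we define $Y$ and compute its cohomology. Section 4 constructs maps in both directions, and §5 shows that they are homotopy inverse.

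### 0.4. Notations and conventions

**0.4.1. Group theoretic notations.** Let $\Phi$, $\Lambda$ and $W$ be the roots, coweight lattice and Weyl group of $T$. Real parts in $\mathfrak t$ refer to $\mathfrak t_{\mathbb R}=\Lambda\otimes\mathbb R$.

Fix a maximal compact subgroup $G_c$ such that $T_c=T\cap G_c$ is a maximal torus of $G_c$. Fix a faithful self-dual representation $E$ with a $G_c$-invariant Hermitian form. Then $G$ is closed in $\operatorname{End}E$, and $\|g\|=\|g^{-1}\|$ for the operator norm. Let $o\in G/G_c$ be the base point. If $A\in gTg^{-1}$ is regular, we call $gT\cdot o$ the *flat* of $A$.

The *type* of an element of $Kt^\mu K$ is $\mu$. Fix $\lambda$, and fix $N$ such that elements of type $\le\lambda$ have poles of order at most $N$ on $E$. We write $\chi:G\to T/W$ for the adjoint quotient.

**0.4.2. Topological notations.** Sheaves have complex coefficients. Homotopy statements about quotient stacks refer to Borel constructions. On a space mapping to $[K\backslash\mathrm{Gr}^{\le\lambda}]$ we again write $\mathcal S$ for the pull-back of $\mathcal S$. A homotopy is *type-preserving* if the type is constant along each track. We use three standard facts, the first two also equivariantly for compact groups.

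- **(T1)** Maps joined by a type-preserving homotopy pull $\mathcal S$ back to isomorphic complexes, compatibly with the maps on cohomology [KS, §2.7].
- **(T2)** The cohomology of a compact subset of a metrizable space is the direct limit of the cohomology of its neighborhoods.
- **(T3)** For each smooth map $x$ from a circle to $G/G_c$ there is a $G$-valued function $k$, holomorphic on the disc and smooth up to the boundary, with $k(t)x(t)=o$. It is unique up to a constant in $G_c$ and depends continuously on $x$. Moreover $\mathrm{Gr}$ is homeomorphic to the space of based polynomial loops in $G_c$ [PS, Ch. 8].

## 1. Recollection on the affine Hecke category

### 1.1. Braids

Let $\widetilde W=\Lambda\rtimes W$. Let $\mathfrak a$ be the standard alcove and $\mathfrak t^{\rm reg}\subset\mathfrak t$ the complement of the complex affine root hyperplanes. The map $x\mapsto e^{2\pi ix}$ identifies $[\mathfrak t^{\rm reg}/\widetilde W]$ with $[T^{\rm rs}/W]$. Its fundamental group is the extended affine braid group. This group has generators $\sigma_v$ for $v\in\widetilde W$, with $\sigma_v\sigma_{v'}=\sigma_{vv'}$ when lengths add.

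We use the following description (cf. [D1]). Consider a path in $\mathfrak t^{\rm reg}$ from $x$ to $vx$, along which an affine root has increasing argument whenever its real part vanishes. Suppose that the real part of the path visits the alcoves $\mathfrak a=w_1\mathfrak a,\ldots,w_n\mathfrak a=v\mathfrak a$, with $w_1=1$, and crosses no wall twice between consecutive ones. Then the path represents
$$\sigma_{w_1^{-1}w_2}\cdots\sigma_{w_{n-1}^{-1}w_n}\,\sigma_{w_n^{-1}v}.\tag{1.1}$$

The element $\gamma$ gives an $F$-point of $[T^{\rm rs}/W]$. We restrict a close convergent approximation to a small counterclockwise circle. This defines the conjugacy class $\beta$.

### 1.2. Central sheaves

On this side we use a new variable $u$. Let $I\subset G(\mathbb C((u)))$ be the Iwahori subgroup of $\mathfrak a$, where $u^\mu$ acts on $\mathfrak t_{\mathbb R}$ by translation by $-\mu$. Let $\mathrm{Fl}$ be the affine flag variety, with base point $e$. In $D^b_I(\mathrm{Fl})$ we have the standard and costandard perverse sheaves $\Delta_v$ and $\nabla_v$. The assignments $\sigma_v\mapsto\Delta_v$ and $\sigma_v\mapsto\nabla_v$ extend multiplicatively to Verdier dual invertible objects $\Delta_b$ and $\nabla_b$, for every braid $b$.

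Let $\mathcal G$ be the group scheme on the $u$-line that equals $G$ away from $0$ and has $\mathcal G(\mathbb C[[u]])=I$. Its Beilinson–Drinfeld Grassmannian $\mathrm{Gr}_{\mathcal G}\to\mathbb A^1$ has general fiber $\mathrm{Gr}$ and special fiber $\mathrm{Fl}$. The nearby cycles of $\mathrm{IC}_\lambda$ form the self-dual central sheaf $\mathsf Z_\lambda$ [Ga], [Zh]. By centrality, the isomorphism class of $\operatorname{Ext}^i(\mathbf 1,\mathsf Z_\lambda*\Delta_b)$ depends only on the conjugacy class of $b$.

**Theorem 1.2.1** (Bezrukavnikov [Be, Theorem 1 and §2.2]). *Let $\mathrm{St}=\widetilde{\mathcal N}\times^L_{\hat{\mathfrak g}}\widetilde{\mathcal N}$, where $\widetilde{\mathcal N}$ is the Springer resolution for $\hat G$. There is a monoidal equivalence $D^b_I(\mathrm{Fl})\cong D^b\mathrm{Coh}^{\hat G}(\mathrm{St})$ under which convolution with $\mathsf Z_\lambda$ becomes tensor product with $V_\lambda$.*

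## 2. Generalized affine Springer fibers of compact elements

From now on $\gamma$ is compact and $X=X_\gamma^{\le\lambda}$.

### 2.1. Normal form

**Lemma 2.1.1.** *In proving Theorems A and B we may assume that $\gamma=t^{-\eta}\tilde\gamma t^\eta$ with $\tilde\gamma=s\exp\xi(t)$, where:*

1. *$s=e^{2\pi ix_0}$ with $mx_0\in\Lambda$ for some integer $m\ge1$;*
2. *$\xi\in t^{1/m}\mathfrak t[t^{1/m}]$, and $\alpha(\xi)\ne0$ for all $\alpha\in\Phi$;*
3. *$ws=s$ and $\xi(e^{2\pi i}t)=w\xi(t)$ for some $w\in W$;*
4. *$\eta$ is a rational cocharacter of a maximal torus of $G_c$, and $\dot w=e^{2\pi i\eta}$ represents $w$.*

*Proof.* Diagonalize $\gamma$ over $\bar F$. This gives $s$, a formal Puiseux series $\xi$, and the monodromy $w$. Choose a representative $\dot w\in G_c$ of finite order, and choose $\eta$ as in (4). Then $\gamma$ is conjugate to $t^{-\eta}\tilde\gamma t^\eta$, because $H^1(F,T_\gamma)=1$.

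It remains to show that $\xi$ may be changed in high order. Let $\gamma'\in T_\gamma(F)$ be close to $\gamma$, and let $gK\in X_{\gamma'}^{\le\lambda}$. The projector onto $\operatorname{Ad}(g^{-1})\mathfrak t_\gamma$ is a polynomial in $\operatorname{Ad}(g^{-1}\gamma'g)$ with bounded coefficients, so it is bounded. Sending $g$ to this projector defines a finite morphism $T_\gamma\backslash G\to\operatorname{End}\mathfrak g$. Hence $\operatorname{Ad}(g^{-1})$ is bounded on $\mathfrak t_\gamma$, uniformly in $g$ and $\gamma'$. For $\gamma'$ close enough to $\gamma$ we therefore have $g^{-1}\gamma gK=g^{-1}\gamma'gK$ on both varieties. So the varieties, the sheaves and the braids agree. ∎

Write $\alpha(\xi)=c_\alpha t^{\nu_\alpha}+\cdots$ with $c_\alpha\ne0$. After rotating $t$ we have $\operatorname{Re}c_\alpha\ne0$ for all $\alpha$. After applying an element of $\widetilde W$ we have $x_0-\operatorname{Re}\xi(t)\in\mathfrak a$ for small $t>0$. Put
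$$\widetilde H=Z_G(s),\qquad H=\widetilde H^\circ,\qquad f(t)=\int_0^t\xi .$$

### 2.2. Sectors and radii

Choose angles
$$\theta_0<0<\theta_1<\dots<\theta_l<\pi<\theta_{l+1}<\dots<\theta_n=\theta_0+2\pi$$
at which none of the functions $\operatorname{Re}(c_\alpha e^{i(\nu_\alpha+1)\theta})$ vanishes. Let $\Sigma_j$ be the sector $\theta_j\le\arg t\le\theta_{j+1}$ in the universal cover of $\mathbb C^\times$. By compactness, a fine enough subdivision has the following properties.

- None of these functions vanishes on $\Sigma_0$, and none vanishes twice on any $\Sigma_j$.
- For each $j$ there is a non-real $v_j$ such that no function $\operatorname{Re}(v_jc_\alpha e^{i\nu_\alpha\theta})$ vanishes on $\Sigma_j$. On each segment across $\Sigma_j$ parallel to $v_j$, we have $\max|t|<\frac32\min|t|$.

Choose $r_0$ so small that the following hold for $0<|t|\le r_0$, with all signs given by the leading terms.

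- **(S1)** The centralizer of $\tilde\gamma(t)$ is $T$.
- **(S2)** Let $\alpha\in\Phi\cup\{0\}$ and $k\in\frac1m\mathbb Z$ be not both zero. Then $\operatorname{Re}(\alpha(f)+2\pi ikt)$ has nonzero derivative along each ray $\theta_j$, and in the direction $v_j$ throughout $\Sigma_j$.
- **(S3)** We have $\|f(t)\|\le|t|/4m$. Outside $\Sigma_0\cup\Sigma_l$, and in thin sectors around the rays, we have $\|f(t)\|\le|\operatorname{Im}t|/4m$.

Put $r_1=r_0/4$. Choose $r_2>0$ such that $4r_2\le r_1|\sin\theta_j|$ for all $j$. We also require $\pi r_2/m$ to be smaller than every nonzero number $|\operatorname{Re}(\mu-\mu')f(r_1e^{i\theta_j})|$, where $\mu,\mu'$ are weights of $E$. Put $r_3=r_2/4$.

Let $B_j=TU_j$ be the Borel subgroup of $H$ whose roots satisfy $\operatorname{Re}\alpha(f)<0$ on the ray $\theta_j$. Then $B:=B_0=B_1$ and $B_n=\dot wB\dot w^{-1}$.

### 2.3. A compact model

After conjugating by a constant, we take $\gamma=\vartheta^{-1}\tilde\gamma\vartheta$ with $\vartheta=(t/r_3)^\eta$. Let $L_c\subset G(\mathbb C[t^{\pm1}])$ be the group of loops that are unitary on $|t|=r_3$, and put $\Gamma=L_c\cap T_\gamma(F)$. An element of $T_\gamma(F)$ has the form $\vartheta^{-1}c\,(t/r_3)^\mu e^{x(t)}\vartheta$, with $c\in T$, $\mu$ rational and $x(0)=0$. It lies in $\Gamma$ exactly when $c\in T_c$ and $x=0$. So $T_\gamma(F)$ is the product of $\Gamma$ and a contractible group, and $\dim\Gamma=\operatorname{rk}G-c(\gamma)$.

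Let $\mathcal A(r)$ be the space of holomorphic maps $A:\{0<|t|<r\}\to G$ that are meromorphic of type $\le\lambda$ at $0$. Give it the topology of locally uniform convergence of $t^NA$. The group $G_c$ acts by conjugation, and $A\mapsto AK$ maps $\mathcal A(r)$ to $\mathrm{Gr}^{\le\lambda}$. Define
$$\mathcal X(r)=\{A\in\mathcal A(r)\mid\chi(A)=\chi(\gamma)\},\qquad \mathcal X_0=\{g^{-1}\gamma g\mid g\in L_c,\ gK\in X\}.$$

The variety $X$ is locally of finite type, and is covered by the translates of a projective subvariety under a lattice in $T_\gamma(F)$ [C1, §4.1], [C2]. Thus $\Gamma$ acts freely, properly and cocompactly on $\{g\in L_c\mid gK\in X\}$. The quotient maps bijectively, hence homeomorphically, to $\mathcal X_0$. Therefore
$$[\Gamma\backslash X]=[\mathcal X_0/G_c],\tag{2.1}$$
compatibly with $\mathcal S$. It also follows that $\mathcal X_0$ is a compact semialgebraic subset of a finite-dimensional space of functions.

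**Proposition 2.3.1.** *For $r_3<r\le r_0$, there is a $G_c$-equivariant type-preserving deformation retraction of $\mathcal X(r)$ onto $\mathcal X_0$.*

*Proof.* We first show how to extend conjugating germs. If $\chi(A)=\chi(\gamma)$, write $A=g_A\tilde\gamma g_A^{-1}$ with $g_A$ multivalued and holomorphic on $0<|t|<r$, and with $g_A^{-1}dg_A\perp\mathfrak t$. This determines $g_A$ up to a constant in $T$. Let $k$ be a meromorphic germ with $kAk^{-1}=A'$. Then $g_{A'}^{-1}kg_A$ takes values in $T$, and its logarithmic derivative $\omega$ is a Puiseux series with monodromy $w$. Let $\omega_{>M}$ be the part of order $>M$, and put
$$k'=g_{A'}\exp\Big(-\int_0^t\omega_{>M}\Big)g_{A'}^{-1}k.$$
This is single-valued and conjugates $A$ to $A'$. It extends to $0<|t|<r$, because the corresponding logarithmic derivative is a finite sum. If $k$ is holomorphic at $0$ and $A'\in\mathcal X_0$, then $k'$ is holomorphic with $k'(0)=k(0)$, once $M$ exceeds a fixed bound.

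Now let $A\in\mathcal X(r)$. For $|t|=r_3$, let $x(t)$ be the point nearest to $o$ in the flat of $A(t)$. By (T3) there is a unique $k$ on $|t|\le r_3$ with $kx=o$ and $k(0)$ positive Hermitian. We claim that $A'=kAk^{-1}$ lies in $\mathcal X_0$.

Tori over the field of convergent Laurent series have trivial $H^1$, so $A$ is conjugate to $\gamma$ by a meromorphic germ. By the first paragraph, $A'=g^{-1}\gamma g$ with $g$ defined on $0<|t|\le r_3$. On the boundary circle, $g\cdot o$ lies in the flat of $\gamma$. So $g\cdot o=\vartheta^{-1}e^{y(t)}o$, where $y$ is $\mathfrak t_{\mathbb R}$-valued with monodromy $w$. Write $y=\operatorname{Re}y_+$, with $y_+$ holomorphic in $t^{1/m}$ and of the same monodromy. Then $\vartheta^{-1}e^{-y_+}\vartheta g$ is unitary on the circle, and lies in $L_c$ by Schwarz reflection. This proves the claim.

Replace $k$ by $k'$. We obtain a holomorphic $k_A$ on $|t|<r$ that conjugates $A$ into $\mathcal X_0$. It is continuous and equivariant in $A$, and equals $1$ on $\mathcal X_0$. Contract it through $k_A(at)$ and then through $k_A(0)^a$, for $0\le a\le1$. ∎

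## 3. Geometry of Stokes data

### 3.1. The variety $Y$

Put $\zeta=e^{2\pi iz/m}$. Let $\mathcal W$ be the set of rational maps $P$ from the $\zeta$-line $\mathbb P^1$ to $G$ such that:

- $P$ is regular outside $\zeta^m=1$, and $P(0)=1$;
- $P(e^{2\pi i/m}\zeta)=sP(\zeta)s^{-1}$;
- $P$ has type $\le\lambda$ at $z=0$.

The coefficients of the polynomial $(\zeta^m-1)^NP$ make $\mathcal W$ an affine variety. We have $P(\infty)\in\widetilde H$.

Expansion in $z$ gives an open embedding $\mathcal W\to\mathrm{Gr}^{\le\lambda}$, $P\mapsto PK$. Indeed, a point $p$ defines a modification of the trivial bundle on $\mathbb P^1$, by $s^kp$ at $z=k$. It lies in the image exactly when this bundle is trivial. In that case $P$ is the unique trivialization normalized at $\zeta=0$, and uniqueness gives the second condition.

Let $U_j^-$ be opposite to $U_j$, and put $\mathsf S=\prod_{j=1}^{n-1}(U_j\cap U_{j+1}^-)$. For $(S_j)\in\mathsf S$ write $h_j=S_1\cdots S_j$.

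**Definition 3.1.1.** The *variety of Stokes data* is
$$Y=\{(P,(S_j))\in\mathcal W\times\mathsf S\mid S_n:=(P(\infty)h_{n-1})^{-1}\dot w^{-1}\in B_n\}.$$
The torus $T$ acts by conjugating $P,S_1,\dots,S_{n-1}$. The map to $\mathrm{Gr}^{\le\lambda}$ is given by $P$.

The homomorphism $h\mapsto u^{-x_0}hu^{x_0}$ identifies $\widetilde H$ with the reductive quotient of the stabilizer of $x_0$ in $G(\mathbb C((u)))$. The image of $I$ in this quotient is $B$. So we get a closed embedding $\widetilde H/B\subset\mathrm{Fl}$ compatible with convolution. It identifies $N_{\widetilde H}(T)/T$ with the stabilizer $\widetilde W_{x_0}$. Let $w_H$ be the longest element of the Weyl group of $H$.

Let $b=\sigma_{a_1}\cdots\sigma_{a_k}$ be a positive braid with $a_i\in\widetilde W_{x_0}$. Let $O(b)$ be the variety of sequences $(B=C_0,C_1,\dots,C_k)$ in $\widetilde H/B$ with successive relative positions $a_i$. We call these sequences *galleries*. The variety $O(b)$ is an affine space on which $T$ acts linearly. With its $B$-action and the map $\mathrm{end}=C_k$, it depends only on $b$ [D2].

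**Proposition 3.1.2.** *The class $\beta$ has a positive representative in the braid group of $\widetilde W_{x_0}$, of length $d(\gamma)$, such that $\mathsf S\cong O(\beta\sigma_{w_H}^2)$ and*
$$Y\cong\{(P,C)\in\mathcal W\times O(\beta\sigma_{w_H})\mid P(\infty)\operatorname{end}(C)\in Bw_HB/B\}.\tag{3.1}$$
*In particular, $Y$ is a $B$-stable open subvariety of $\mathrm{Gr}^{\le\lambda}\times O(\beta\sigma_{w_H})$.*

*Proof.* Let $t$ run over a small circle, starting on the positive axis. The class $\beta$ is given by $x_0+\xi/2\pi i$, which is freely homotopic to $x_0-\xi$. Take the latter as representative. It stays near $x_0$, so only the roots of $H$ matter. Their arguments increase, so $\beta$ is positive by (1.1). Its length is the sum of $\nu_\alpha$ over the roots of $H$, which is $d(\gamma)$.

The path $x_0-f$ is linearly homotopic to $x_0-t\xi$. It therefore represents $\beta$ times the full twist $\sigma_{w_H}^2$. Write $B_j=w_jBw_j^{-1}$ with $w_j$ in the Weyl group of $H$. Then (1.1) applies to this path with these $w_j$. By the Bruhat decomposition,
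$$(S_j)\longmapsto(B,\ h_1\dot w_2B,\ \dots,\ h_{n-1}\dot w_nB,\ h_{n-1}\dot wB)\tag{3.2}$$
is an isomorphism $\mathsf S\to O(\beta\sigma_{w_H}^2)$.

The equation of $Y$ says that the gallery ends at $P(\infty)^{-1}B$. A gallery of type $\beta\sigma_{w_H}^2$ consists of a gallery $C$ of type $\beta\sigma_{w_H}$ and a point in position $w_H$ relative to $\operatorname{end}(C)$. This gives (3.1). ∎

Formula (3.2) also attaches a gallery to every element of $\prod_{j=1}^{n-1}B_j$.

### 3.2. Cohomology of $Y$

**Proposition 3.2.1.** *In $D^b_T(\mathrm{pt})$ we have $R\Gamma(Y,\mathrm{IC}_\lambda)\cong(\mathsf Z_\lambda*\nabla_\beta)_e[-d(\gamma)]$, where the subscript denotes the stalk.*

*Proof.* Let $q:\mathcal W\to\widetilde H/B$ send $P$ to $P(\infty)B$. We first show that
$$q_*\mathrm{IC}_\lambda\cong\mathsf Z_\lambda|_{\widetilde H/B}.\tag{3.3}$$

A point of $\mathrm{Gr}_{\mathcal G}$ over $u_0$ is a $\mathcal G$-torsor trivialized away from $u_0$. Pull it back along $u=\zeta^m$ and twist by $u^{x_0}$. We get a $G$-bundle on $\mathbb P^1$, equivariant for the $m$-th roots of unity, with a $B$-reduction at $0$ and a trivialization away from $\zeta^m=u_0$. Let $\mathcal U$ be the open locus where this bundle is trivial.

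On $\mathcal U$ there is a unique global trivialization that agrees with the given one at $\infty$. A point of $\mathcal U$ is thus described by $u_0$, the comparison matrix $1+\sum_{k>0}g_k\zeta^{-k}$, and the position $\tilde q\in\widetilde H/B$ of the reduction. Over $u_0=1$ and in type $\le\lambda$, the comparison matrix is $P\cdot P(\infty)^{-1}$ with $P\in\mathcal W$, and $\tilde q=q$.

Rescaling $\zeta$ preserves $\tilde q$ and acts with positive weights on $u_0$ and the $g_k$. So it contracts $\mathcal U$ onto $\widetilde H/B\subset\mathrm{Fl}$. Let $j$ be the inclusion of the part of $\mathcal U$ over $\mathbb R_{>0}$ into the part over $\mathbb R_{\ge0}$. The nearby cycles are the restriction of $j_*\mathrm{IC}_\lambda$ to $u_0=0$. Since $j_*\mathrm{IC}_\lambda$ is conic, the contraction principle [KS, Proposition 3.7.5] gives
$$(j_*\mathrm{IC}_\lambda)|_{\widetilde H/B}\cong\tilde q_*j_*\mathrm{IC}_\lambda\cong q_*\mathrm{IC}_\lambda.$$
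These isomorphisms are $T$-equivariant, hence also $B$-equivariant. This proves (3.3).

Put $\mathcal F=(\mathsf Z_\lambda*\nabla_\beta)|_{\widetilde H/B}$, $\mathcal F'=\mathcal F*\nabla_{w_H}$ and $\ell=\ell(w_H)$. Consider the map $(P,C)\mapsto P(\infty)\operatorname{end}(C)$ on $\mathcal W\times O(\beta\sigma_{w_H})$. By (3.3), the direct image of $\mathrm{IC}_\lambda$ under this map is $\mathcal F'[-d(\gamma)-\ell]$. By (3.1), $Y$ is the preimage of the open cell $Bw_HB/B$. Hence
$$R\Gamma(Y,\mathrm{IC}_\lambda)=\mathcal F'_{w_H}[-d(\gamma)-\ell].$$
Finally $\mathcal F=\mathcal F'*\Delta_{w_H}$, so
$$\mathcal F_e=R\Gamma_c(Bw_HB/B,\mathcal F')[\ell]=\mathcal F'_{w_H}[-\ell].\qquad∎$$

The last step is the familiar relation between the full twist and Serre duality [BBM], [GHMN].

## 4. Difference equations with small step

For $A\in\mathcal A(r)$ and $\hbar>0$ we study $G$-valued solutions of
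$$\Psi(t+\hbar)=A(t)\Psi(t)s^{-1}.\tag{4.1}$$
From now on $z=t/\hbar$. The equation continues solutions meromorphically along horizontal lines. A quotient $Q=\Psi^{-1}\Psi'$ of two solutions satisfies $Q(t+\hbar)=sQ(t)s^{-1}$, so it is a function of $\zeta$.

### 4.1. Moderate families

Suppose that for each small $\delta>0$ we have a parameter space $\Pi_\delta$ with a continuous function $\hbar:\Pi_\delta\to(0,\delta]$. A *family* is a system of continuous functions on the $\Pi_\delta$, considered as $\delta\to0$. The terms "bounded" and $o(1)$ refer to this limit, uniformly on $\Pi_\delta$.

A family $x$ is *moderate* if for every $\epsilon>0$ we have $|x|\le e^{\epsilon/\hbar}$ for all small $\delta$. Moderate families form a ring $\mathbb M$. We write $\equiv$ for congruence modulo the ideal
$$\mathbb I=e^{-\pi r_2/m\hbar}\,\mathbb M.$$
An $\mathbb M$-point of a variety gives a continuous map from $\Pi_\delta$ to that variety for small $\delta$. Since $1+\mathbb I\subset\mathbb M^\times$, we have:

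- **(O)** An $\mathbb M$-point of a variety that is congruent to an $\mathbb M$-point of an open subvariety is itself an $\mathbb M$-point of that subvariety.

A family of solutions $\Psi$ is *adapted to $\Sigma_j$* if $\Psi e^{-f/\hbar}$ is holomorphic and moderate on the $\hbar$-neighborhood of every compact subset of $\Sigma_j\cap\{0<|t|\le r_1\}$.

### 4.2. Adapted solutions

**Lemma 4.2.1.** *Let $\Omega$ be a bounded open convex polygon without horizontal sides, and let $\varphi$ be holomorphic near $\overline\Omega$. Suppose that for every $k\in\mathbb Z$ there is a vertex $t_k$ that can be reached from each point of $\Omega$ by at most two segments in $\overline\Omega$, along which $\operatorname{Re}(\varphi-2\pi ikt)$ does not decrease.*

*Let $R$ be holomorphic near $\overline\Omega$ and let $0<\hbar\le1$. Then there is a holomorphic $y$ on $\Omega+[0,\hbar]$ such that, for $t\in\Omega$,*
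$$y(t+\hbar)-y(t)=R(t),\qquad|e^{\varphi/\hbar}y|(t)\le\frac{C}{\hbar\,\varrho(t)}\sup_\Omega|e^{\varphi/\hbar}R|.$$
*Here $\varrho(t)=\min(1,\operatorname{dist}(t,\partial\Omega))$, and $C$ depends only on $\sup|\varphi'|$, the diameter and the slopes of the sides. The solution is linear in $R$ and continuous in $(R,\hbar)$.*

*Proof.* Let $t_-$ and $t_+$ be the lowest and highest vertices, and put $q=e^{2\pi i(x-t)/\hbar}$. By the residue theorem, one solution is
$$\frac1\hbar\int_{t_-}^{t_+}\frac{R(x)}{q-1}\,dx,$$
where the path passes between $t-\hbar$ and $t$. For $t\in\Omega$ take the broken line through $t'=t-\frac12\min(\hbar,\varrho(t))$. On its upper and lower segments respectively, write
$$\frac1{q-1}=-\sum_{k=0}^Mq^k+\frac{q^{M+1}}{q-1},\qquad\frac1{q-1}=\sum_{k=-M}^{-1}q^k+\frac{q^{-M}}{q-1}.$$

On these segments $|x-t'|\le C_1|\operatorname{Im}(x-t')|$ and $|q-1|\ge c\,\varrho(t)$. If $2\pi M\ge C_1\sup|\varphi'|$, the two remainder terms therefore satisfy the required bound.

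The other terms are $\hbar^{-1}\int_{t_\pm}^{t'}q^kR\,dx$ with $|k|\le M$. Replace the lower limit by $t_k$. This changes the solution by a constant multiple of the periodic function $e^{-2\pi ikt/\hbar}$. Integration along the two given segments bounds the new term. ∎

Let $A$ be near $\mathcal X(2r_1)$. Then $A(r_1)$ is conjugate to a unique element of $T$ near $\tilde\gamma(r_1)$. A *frame* of $A$ is a $\phi\in G$ such that $\phi^{-1}A(r_1)\phi$ is this element, and such that $\phi\cdot o$ is the point nearest to $o$ in the flat of $A(r_1)$. Frames form a $T_c$-torsor, whose total space we mark with a dagger.

**Proposition 4.2.2.** *Let $\mathcal C\subset\mathcal X(2r_1)$ be compact and $G_c$-stable. There are invariant neighborhoods $\mathcal A_\delta\subset\mathcal A(2r_1)$ of $\mathcal C$ and numbers $\hbar_\delta>0$ with the following property. On $\Pi_\delta=\mathcal A_\delta^\dagger\times(0,\hbar_\delta]$ there are families of solutions $\Psi_j$ adapted to $\Sigma_j$, for $0\le j<n$.*

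*They are equivariant for $G_c$ on the left and $T_c$ on the right. For $A\in\mathcal C$, the function $\Psi_je^{-f/\hbar}$ is bounded on each compact subset of $\Sigma_j\cap\{0<|t|\le r_1\}$.*

*Proof.* Fix $\delta$. For $\mathcal A_\delta$ small and $\delta/2\le|t|\le7r_1/4$, we can write $A=g\,s\exp(\xi_A)\,g^{-1}$ with $\xi_A$ close to $\xi$. Normalize $g$ by $g(r_1)=\phi$ and $g^{-1}dg\perp\mathfrak t$. Let $f_A$ be the primitive of $\xi_A$ that equals $f$ at $r_1$. Shrink $\mathcal A_\delta$ so that $\|f_A-f\|\le\delta$ near our sectors. Put
$$D=s\exp\frac{f_A(t+\hbar)-f_A(t)}{\hbar},\qquad\mathcal E(g)=g(t+\hbar)^{-1}A(t)g(t)D(t)^{-1}.$$
Then $ge^{f_A/\hbar}$ solves (4.1) exactly when $\mathcal E(g)=1$. We have
$$\mathcal E(ge^x)=e^{-x(t+\hbar)}\,\mathcal E(g)\,e^{\operatorname{Ad}(D)x(t)}.$$

Initially $\mathcal E(g)=1+O(\hbar)$. Suppose that $\mathcal E(g)=1+\hbar^kR+O(\hbar^{k+1})$. The substitution $x=\hbar^{k-1}\int_{r_1}^tR_{\mathfrak t}$ removes the $\mathfrak t$-component of $R$. A further substitution of order $\hbar^k$ removes the root components, since $s\exp\xi_A$ is regular. After doing this for $k=1,2$, we have $\mathcal E(g)=\exp R$ with $R=O(\hbar^3)$.

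Cut $\Sigma_j$ by two segments parallel to $v_j$ to obtain the smallest trapezoid containing $\Sigma_j\cap\{\delta\le|t|\le r_1\}$. Let $\Omega$ be a slightly larger trapezoid with parallel sides. Consider on $\Omega$ the linearized equation
$$x(t+\hbar)-\operatorname{Ad}(D)x(t)=R(t).$$
For $\alpha\in\Phi\cup\{0\}$ substitute $x_\alpha=e^{\varphi/\hbar}y$, where $\varphi=\alpha(f_A)+2\pi i\alpha(x_0)t$. This gives an equation of the form in Lemma 4.2.1.

The hypothesis of that lemma follows from (S2), which persists for $f_A$ and $\Omega$. Unless the function in question is constant, move parallel to $v_j$ in the direction of increase until you reach a side. Then follow that side in the direction of increase.

Now apply Newton's method on trapezoids $\Omega_k$ decreasing to $\Omega$, with gaps comparable to $2^{-k}$. The successive errors satisfy
$$\epsilon_{k+1}\le C(2^k\hbar^{-1}\epsilon_k)^2,\qquad\epsilon_0=O(\hbar^3).$$
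For small $\hbar$ the iteration converges uniformly and changes $g$ by $O(\hbar^2)$. Put $\Psi_j=ge^{f_A/\hbar}$.

Every step is continuous and equivariant. For $\hbar_\delta$ small we get $\|\Psi_je^{-f/\hbar}\|\le e^{2\delta/\hbar}$ on $\Omega$. For $A\in\mathcal C$ we have $f_A=f$, and the limit of $g$ as $\hbar\to0$ does not depend on $\delta$. This gives the last assertion. ∎

On the next sheet we put $\Psi_n(e^{2\pi i}t)=\Psi_0(t)\dot w^{-1}$. This solution is adapted to $\Sigma_n=e^{2\pi i}\Sigma_0$.

### 4.3. The direct problem

**Lemma 4.3.1.** *Let $Q$ be the quotient of two solutions adapted to sectors containing the ray $\theta_j$. There is $S\in B_j(\mathbb M)$ such that, for every fixed $y>0$,*
$$e^{\pi|\operatorname{Im}t|/m\hbar}(Q-S)$$
*is moderate on the strip $y\le|\operatorname{Im}t|\le r_2$ in the half-plane of the ray. The same bound holds for the sum of the norms of the terms of its Laurent series in $\zeta$.*

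*The construction of $S$ commutes with left and right multiplication by $T_c$. If $e^{f/\hbar}Qe^{-f/\hbar}$ is bounded on compact parts of the ray, then the $T$-component of $S$ is bounded.*

*Proof.* Suppose the ray lies in the upper half-plane. The other case is symmetric. Write $Q=\sum Q_k\zeta^k$, and decompose $Q_k$ into blocks indexed by pairs of weights of $E$. Fix $t$ on the ray with $0<|t|\le r_1$. By Cauchy's formula,
$$Q_k^{\mu\mu'}\exp\Big(\frac{\operatorname{Re}(\mu-\mu')f(t)-2\pi k\operatorname{Im}t/m}{\hbar}\Big)$$
is moderate, uniformly in $k$.

Letting $t$ approach $0$ shows that $Q_0$ is moderate. Taking $\operatorname{Im}t=y/4$ and using (S3) bounds the terms with $k>0$ as required. Taking $|t|=r_1$ bounds those with $k<0$. By the choice of $r_2$, it also gives $Q_0^{\mu\mu'}\equiv0$ whenever $\operatorname{Re}(\mu-\mu')f(r_1e^{i\theta_j})>0$. Moreover $Q_0$ commutes with $s$.

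These linear conditions cut out in $G$ the centralizer of $s$ in a Borel subgroup, and this centralizer is $B_j$. So $Q(ir_2)\in G(\mathbb M)$ lies in $B_j$ modulo $\mathbb I$. As in (O), it lies in the big cell of that Borel subgroup. Obtain $S$ by setting to zero its root coordinates outside $B_j$. Then $S\equiv Q_0$. The last assertion holds because conjugation by $e^{f/\hbar}$ does not change the diagonal blocks. ∎

Apply the lemma to $\Psi_{j-1}^{-1}\Psi_j$ for $1\le j\le n$, in the setting of Proposition 4.2.2. Call the results $S'_j\in B_j(\mathbb M)$, and put $h'_j=S'_1\cdots S'_j$.

**Proposition 4.3.2.** *There is a point $\mathrm{RH}=(P,(S_j))\in Y(\mathbb M)$, invariant under $G_c$ and equivariant under $T_c$, such that:*

1. *$PK=\Psi_0(\hbar z)^{-1}K$, and $P$ has the same type as $A$;*
2. *$\Psi_0P=\Psi_l\,(h'_l)^{-1}R$, where $R$ is holomorphic and $R\equiv1$ on $|\operatorname{Im}t|\le r_2$;*
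3. *the gallery of $(S_j)$ is congruent to the gallery of $(S'_j)$.*

*Proof.* In the strip $|\operatorname{Im}t|\le2r_2$, the solution $\Psi_0$ is holomorphic off $\hbar\mathbb Z_{\le0}$, and $\Psi_l$ is holomorphic off $\hbar\mathbb Z_{>0}$. Put $Q=\Psi_0^{-1}\Psi_l(h'_l)^{-1}$. Since $\Psi_0(t)^{-1}=s^{-1}\Psi_0(t+\hbar)^{-1}A(t)$, the type of $Q$ at $0$ is that of $A$.

Regard $|\operatorname{Im}t|\le r_2$ as an annulus in the $\zeta$-line. By Lemma 4.3.1, $Q\equiv1$ on the inner circle and $Q\equiv(h'_n\dot w)^{-1}$ on the outer circle.

By the inverse function theorem in the Wiener algebra, a loop congruent to $1$ is a product, in either order, of a factor holomorphic inside and a factor holomorphic outside, both congruent to $1$. Apply this to $Q$ on the inner circle, and divide on the right by the outside factor. Then apply it on the outer circle, after removing the constant $(h'_n\dot w)^{-1}$, and divide on the right by the inside factor. Finally normalize at $\zeta=0$. We obtain
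$$P=QR\in\mathcal W,\qquad R\equiv1,\qquad P(\infty)h'_n\dot w\equiv1.$$
The function $Q$ is moderate on $\operatorname{Im}t=y$ for arbitrarily small fixed $y>0$. Hence the coefficients of $(\zeta^m-1)^NP$ are moderate, and $P\in\mathcal W(\mathbb M)$.

The gallery of $(S'_1,\dots,S'_{n-1})$ ends at $h'_n\dot wB\equiv P(\infty)^{-1}B$. Let $C$ be its image in $O(\beta\sigma_{w_H})$. By (O), replacing the last point by $P(\infty)^{-1}B$ gives a congruent gallery of type $\beta\sigma_{w_H}^2$. We define $\mathrm{RH}=(P,C)$ using (3.1). ∎

### 4.4. The inverse problem

Fix $r\le r_0$ and a point $(P,(S_j))\in Y(\mathbb M)$. Here we take $\hbar$ locally constant on $\Pi_\delta$. We construct a difference equation on the disc of radius $r$ from these data.

Let $\tau$ be the $T$-component of $S_n$, with polar decomposition $\tau_c\tau_+$. Write $\log\tau_+=(1-w)\kappa_0+\kappa_1$, where $\kappa_0\in\mathfrak t_{\mathbb R}$ and $\kappa_1\in\mathfrak t_{\mathbb R}^w$ depend linearly on $\log\tau_+$. Then $\hbar\kappa_0$ and $\hbar\kappa_1$ are $o(1)$. Put $\kappa(t)=\kappa_0+\kappa_1\log t/2\pi i$ and
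$$p_j=h_j\ \ (0\le j<l),\qquad p_j=Ph_j\ \ (l\le j<n),\qquad p_n=\dot w^{-1}\tau^{-1}.$$

Choose a $G$-valued meromorphic $\Psi$ on $|t|\le r$, holomorphic off $\hbar\mathbb Z_{\le0}$, such that $\Psi P$ is holomorphic at these points. This can be done continuously in $P$: by (T3), multiply successively on the left by polynomial loops centered at these points. Define
$$g_j=\Psi\,p_j\,e^{\kappa-f/\hbar}.$$
This function is holomorphic on a sector slightly larger than $\Sigma_j$.

Near the ray $\theta_j$, the matrix $p_{j-1}^{-1}p_j$ is an element of $U_j(\mathbb M)$, up to an error that is a moderate multiple of $|\zeta|$ for $j=l$ and of $|\zeta|^{-1}$ for $j=n$. By (S3) and the definition of $U_j$,
$$g_{j-1}^{-1}g_j=1+o(1)\tag{4.2}$$
on compact parts of a thin sector around that ray. The choice of $\kappa$ gives
$$g_n(e^{2\pi i}t)=g_0(t)\,\dot w^{-1}\tau_c^{-1},$$
and the last two factors are unitary.

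On $|t|=r$, join $g_{j-1}$ to $g_j$ by $g_{j-1}\exp(a(\theta)\log g_{j-1}^{-1}g_j)$, with a fixed smooth cutoff $a$. This gives a smooth path $\tilde g$ in $G$ such that $\tilde g\cdot o$ is a smooth loop. By (T3) there is a unique $k$, holomorphic on the disc, such that $k\tilde g$ is unitary and equals $1$ at $t=r$. Replace $\Psi$ by $k\Psi$. The result does not depend on the first choice of $\Psi$. Define
$$\mathrm{Inv}_r(P,(S_j))=A(t):=\Psi(t+\hbar)\,s\,\Psi(t)^{-1}.$$

**Proposition 4.4.1.**

1. *The map $\mathrm{Inv}_r$ takes values in $\mathcal A(r/2)$. It is continuous, $T_c$-equivariant and type-preserving, and $\mathrm{Inv}_r^*\mathcal S\cong\mathcal S$.*
2. *There is a compact $G_c$-stable set $\mathcal C_r\subset\mathcal X(r/2)$, independent of the family, such that $A$ lies in any given neighborhood of $\mathcal C_r$ for small $\delta$.*
3. *For $r=r_0$ and $j<n$, the solution $\Psi p_j$ is adapted to $\Sigma_j$.*

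*Proof.* Both $\Psi$ and $\Psi P$ solve (4.1), so $A$ is holomorphic away from $0$. At $0$ we have $AK=\Psi(t+\hbar)s\cdot PK$ with $\Psi(t+\hbar)s\in K$. So (1) follows from the $K$-equivariance of $\mathcal S$, and from (T1) applied to the rescaling $z=t/\hbar$.

For $r'\le r$, let $M(r')$ be the maximum of $\log\|g_j\|$ on $\Sigma_j\cap\{|t|=r'\}$ over all $j$. Then $M(r)=o(1)$. The functions $\log\|g_j\|$ are subharmonic. On a fixed annulus they agree on overlaps up to some $\epsilon=o(1)$, by (4.2).

Choose angular cutoffs $a_j$, equal to $1$ on $\Sigma_j$ and to $0$ near the edges of the larger sector. Then
$$\max_j\big(\log\|g_j\|+2\epsilon a_j\big)+C\epsilon(\log|t|)^2$$
is single-valued, and subharmonic for a suitable constant $C$. Hence, for fixed $r''>0$ and $r''\le r'\le r$,
$$M(r')\le\frac{\log(r/r')}{\log(r/r'')}\,M(r'')+o(1).\tag{4.3}$$

We also need an inequality in the other direction. Put $\Theta=(\zeta^m-1)^N$. Then $\Theta\Psi$ is holomorphic on the disc, and $\|\Theta p_j^{\pm1}\|\le e^{(C|t|+o(1))/\hbar}$. Move $r''$ by at most $\hbar$ into $\hbar(\frac12+\mathbb Z)$, so that $|\Theta|$ is bounded below on $|t|=r''$. The maximum principle for $\Theta\Psi$ gives
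$$M(r'')\le M(r')+(Cr'+o(1))/\hbar,$$
with $C$ independent of $r'$ and $r''$.

Take $r'=\sqrt{rr''}$ and combine the two inequalities. We get $\hbar M(r'')\le2C\sqrt{rr''}+o(1)$. Since $r''$ is arbitrarily small, (4.3) now gives
$$M(r')\le o(1)\,\hbar^{-1}\log(r/r')+o(1),\tag{4.4}$$
uniformly on compact subsets of $(0,r]$. This proves (3).

By (4.4), $\|g_j^{\pm1}\|\le1+o(1)$ within distance $O(\hbar)$ of the boundary circle. For $t_0$ in the boundary arc of $\Sigma_j$, the functions $z\mapsto g_j(t_0+\hbar z)$ therefore form a normal family. Every limit is a holomorphic map from a half-plane to $G_c$, so it is constant. Hence $g_j(t+\hbar)-g_j(t)=o(1)$ on $|t|=r-2\hbar$. On this circle,
$$A(t)=g_j(t+\hbar)\big(\tilde\gamma(t)+o(1)\big)g_j(t)^{-1}=g_j\tilde\gamma g_j^{-1}+o(1).$$
By the maximum principle, $t^NA$ is bounded by a constant independent of the family, and $\chi(A)\to\chi(\gamma)$ on compact subsets of the punctured disc. Montel's theorem gives (2). ∎

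## 5. Proof of the main results

### 5.1. The comparison theorem

Choose a compact $G_c$-stable set $\mathcal C\subset\mathcal X(2r_1)$ that contains $\mathcal X_0$ and the tracks of $\mathcal C_{r_0}$ under the retraction of Proposition 2.3.1. For small $\delta$, Proposition 4.3.2 gives maps
$$\mathrm{RH}_\hbar:[\mathcal A_\delta/G_c]\to[Y/T_c],\qquad0<\hbar\le\hbar_\delta.$$
They are continuous in $\hbar$, so any two are joined by a type-preserving homotopy.

Let $|y|$ be a $T_c$-invariant norm of the coefficients of $y\in Y$, and put $Y_R=\{|y|\le R\}$. By semialgebraic triviality, for all large $R$ the inclusion $Y_R\subset Y$ is a homotopy equivalence and induces an isomorphism on cohomology with coefficients in $\mathcal S$. The same then holds for Borel constructions. Fix such an $R$.

**Lemma 5.1.1.** *Let $\delta$ be small, and let $\hbar$ be small depending on $\delta$. Then $\mathrm{RH}_\hbar\circ\mathrm{Inv}_{r_0}$ is joined to the inclusion $[Y_R/T_c]\to[Y/T_c]$ by a type-preserving homotopy.*

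*Proof.* For small $\hbar$ we have $\mathrm{Inv}_{r_0}(Y_R)\subset\mathcal A_\delta$. As parameters take such values of $\hbar$, a point $y=(P,C)\in Y_R$, and a frame of $A=\mathrm{Inv}_{r_0}(y)$. We have two solutions adapted to $\Sigma_j$, namely $\Psi p_j$ and $\Psi_j$. Put $Q^{(j)}=(\Psi p_j)^{-1}\Psi_j$.

Apply Lemma 4.3.1 to $Q^{(j)}$ on both edges of $\Sigma_j$. For $j\ne0,l$, both resulting constants are congruent to $Q^{(j)}$ on the same line $\operatorname{Im}t=\pm r_2$. For $j=0,l$, the function $Q^{(j)}$ is holomorphic on the whole strip $|\operatorname{Im}t|\le r_2$. Both constants are then congruent to its constant Laurent coefficient, and so to $Q^{(j)}$ on the whole strip. In every case we obtain $b_j\in B_j(\mathbb M)$ that lies in $B_{j+1}$ modulo $\mathbb I$.

Since $\Psi_{j-1}^{-1}\Psi_j=(Q^{(j-1)})^{-1}p_{j-1}^{-1}p_jQ^{(j)}$, we get
$$S'_j\equiv b_{j-1}^{-1}S_jb_j\qquad(1\le j<n).$$
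By Proposition 4.3.2 it follows that
$$\mathrm{RH}(A)=(e^xb_0^{-1}PK,\ C'),\qquad x=\log\big((Q^{(0)})^{-1}b_0\big)\equiv0,\qquad C'\equiv b_0^{-1}C.$$
Here $x$ is a holomorphic function of $z$ near $0$.

Consider the homotopy
$$\big(e^{ax}b_0^{-1}PK,\ \ aC'+(1-a)\,b_0^{-1}C\big),\qquad0\le a\le1,$$
in $\mathrm{Gr}^{\le\lambda}\times O(\beta\sigma_{w_H})$. It preserves types and is congruent to $b_0^{-1}y\in Y(\mathbb M)$. By (O) it stays in $Y$. Then contract $b_0\in B$ to its component in $T_c$. Everything is equivariant under $T_c$ and under change of frame. The final map induces the inclusion on quotient stacks. ∎

Since $\mathrm{RH}$ is moderate, it maps $\mathcal X_0^\dagger$ into $Y_{R(\hbar)}$, where $R(\hbar)=e^{\epsilon_\delta/\hbar}$ for suitable positive $\epsilon_\delta\to0$. Proposition 4.4.1 applies to the tautological family on these sets.

**Lemma 5.1.2.** *For small $\delta$, the map $\mathrm{Inv}_{r_2}\circ\mathrm{RH}_\hbar$ is joined to the inclusion $[\mathcal X_0/G_c]\to[\mathcal A(r_2/2)/G_c]$ by a type-preserving homotopy. As $\delta\to0$, this homotopy lies in any given neighborhood of a fixed compact set $\mathcal C'\subset\mathcal X(r_2/2)$.*

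*Proof.* Let $A\in\mathcal X_0$. By Proposition 4.3.2(1), we may take $\Psi_0$ as the first choice of $\Psi$ in §4.4. We claim that the resulting functions $g_j$ are bounded on $|t|=r_2$.

The $T$-components of the $S'_j$ are bounded, by Proposition 4.2.2 and Lemma 4.3.1. Use the decompositions $B_j=(U_j\cap U_{j+1}^-)(B_j\cap B_{j+1})$ successively. With Proposition 4.3.2(3), they give $h'_j\equiv h_jb_j$, where $b_j\in(B_j\cap B_{j+1})(\mathbb M)$ has bounded $T$-component. Also $S_n\equiv b_{n-1}S'_n$, so $\kappa$ is bounded.

By Lemma 4.3.1 and Proposition 4.3.2(2), on $\Sigma_j\cap\{|t|=r_2\}$ we have
$$\Psi_0p_j=\Psi_jb_j^{-1}(1+\epsilon_j).$$
Here $\epsilon_j\equiv0$ for $j=0,l$, and $e^{\pi|\operatorname{Im}t|/m\hbar}\epsilon_j$ is moderate for the other $j$. Thus
$$g_j=\big(\Psi_je^{-f/\hbar}\big)\big(e^{f/\hbar}b_j^{-1}e^{-f/\hbar}\big)\big(1+e^{f/\hbar}\epsilon_je^{-f/\hbar}\big)e^\kappa.$$
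The first factor is bounded by Proposition 4.2.2. The second is bounded because, by (S2), the roots of $B_j\cap B_{j+1}$ satisfy $\operatorname{Re}\alpha(f)<0$ on the whole arc. The third is bounded by (S3). This proves the claim.

The normalizing function $k$ of §4.4 is therefore bounded on the circle, hence on the disc. We have
$$\mathrm{Inv}_{r_2}(\mathrm{RH}_\hbar(A))=k(t+\hbar)A(t)k(t)^{-1}.$$
Deform $k$ through $k(at)$ to $k(0)$, and then to the unitary part of $k(0)$. This homotopy is equivariant and type-preserving. It ends at a $G_c$-conjugate of $A$, so at the inclusion of quotient stacks. Along it $k$ stays bounded, and $k(t+\hbar)-k(t)\to0$ locally uniformly by Cauchy's estimates. Montel's theorem gives $\mathcal C'$. ∎

**Proof of Theorem B.** By (2.1), it suffices to study the restriction of $\mathrm{RH}_\hbar$ to $[\mathcal X_0/G_c]$. There $\mathrm{RH}_\hbar^*\mathcal S\cong\mathcal S$, by Lemma 5.1.2, (T1) and Proposition 4.4.1(1). Enlarge $\mathcal C'$ so that it is $G_c$-stable and contains $\mathcal X_0$ and $\mathcal C_{r_2}$.

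*Surjectivity.* Put $X'=\mathcal X_0^\dagger/G_c$. This is a compact subanalytic $T_c$-space, and $H^*_{G_c}(\mathcal X_0,\mathcal S)=H^*_{T_c}(X',\mathcal S)$ is finitely generated over $H^*(BT_c)$. Choose finitely many generators. They extend to $\mathcal C'$ by Proposition 2.3.1, and then to a neighborhood of $\mathcal C'$ by (T2).

For small $\delta$, this neighborhood contains $\mathrm{Inv}_{r_2}(Y_{R(\hbar)})$ and the homotopy of Lemma 5.1.2. So the generators are pulled back from $Y_{R(\hbar)}$, and hence from $Y$ when $\hbar$ is small. Since $\mathrm{RH}_\hbar^*$ is $H^*(BT_c)$-linear, it is surjective.

*Injectivity.* Fix a small $\delta$. Suppose that $c\in H_{T_c}^*(Y,\mathcal S)$ pulls back to zero on $\mathcal X_0$. By the choice of $\mathcal C$, it pulls back to zero on $\mathcal C_{r_0}$. By (T2) it pulls back to zero on a neighborhood $\mathcal A'\subset\mathcal A_\delta$ of $\mathcal C_{r_0}$. By (T1), the same neighborhood works for every $\hbar\le\hbar_\delta$. For small $\hbar$ we have $\mathrm{Inv}_{r_0}(Y_R)\subset\mathcal A'$. Lemma 5.1.1 then gives $c|_{Y_R}=0$, so $c=0$.

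*Homotopy equivalence.* The spaces $\mathcal X_0$, $\mathcal X_0^\dagger$ and $Y$ are equivariant Euclidean neighborhood retracts. So equivariant maps and homotopies into them extend from compact sets to neighborhoods. Extend the retraction of Proposition 2.3.1 from $\mathcal C'$ to a neighborhood, and compose it with $\mathrm{Inv}_{r_2}$. By Lemma 5.1.2 this gives a left homotopy inverse of $\mathrm{RH}_\hbar$.

Similarly, on a neighborhood of $\mathcal C_{r_0}$ independent of $\hbar$, the map $\mathrm{RH}_\hbar$ is homotopic to its composite with the extended retraction. Lemma 5.1.1 then gives a right homotopy inverse. ∎

### 5.2. Passage to the dual group

**Proof of Theorem A.** The map $\mathrm{RH}_\hbar:X'\to Y$ is $T_c$-equivariant. It gives a morphism $R\Gamma(Y,\mathcal S_\lambda)\to R\Gamma(X',\mathcal S_\lambda)$ in $D^b_{T_c}(\mathrm{pt})=D^b_T(\mathrm{pt})$. Its cone has no equivariant cohomology, by Theorem B. As $T$ is connected, the cone is zero. Proposition 3.2.1 gives
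$$R\Gamma(X',\mathcal S_\lambda)\cong(\mathsf Z_\lambda*\nabla_\beta)_e\,[-d(\gamma)-\langle2\rho,\lambda\rangle].\tag{5.1}$$

Since $X'$ is compact, Verdier duality turns this into
$$R\Gamma(X',\mathbb D_{X'}\mathcal S_\lambda)\cong i_e^!(\mathsf Z_\lambda*\Delta_\beta)\,[d(\gamma)+\langle2\rho,\lambda\rangle].$$
Take equivariant cohomology in degree $k$. On the right we get $\operatorname{Ext}^i(\mathbf 1,\mathsf Z_\lambda*\Delta_\beta)$, with $i=k+d(\gamma)+\langle2\rho,\lambda\rangle$.

On the left we use $[X'/T_c]=[\Gamma\backslash X]$. Under this identification $\mathbb D_{X'}\mathcal S_\lambda$ corresponds to $\mathbb D_X\mathcal S_\lambda[c(\gamma)]$, because $\dim T_c-\dim\Gamma=c(\gamma)$. So we get $H^\Gamma_{-k-c(\gamma)}(X,\mathcal S_\lambda)$, and $-k-c(\gamma)=2d_{\gamma,\lambda}-i$.

This proves the first isomorphism. The second follows from Theorem 1.2.1, since $\hat G$ is reductive. ∎

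### 5.3. Euler characteristics

Consider the extended affine Hecke algebra, normalized by $(T_a-v)(T_a+v^{-1})=0$ for simple reflections $a$. Let $\operatorname{tr}$ be the coefficient of $T_1$. Let $z_\lambda$ be the Bernstein central element attached to the character of $V_\lambda$. Write $\beta=\sigma_{a_1}\cdots\sigma_{a_d}\sigma_\omega$ with $a_i$ simple and $\omega$ of length zero.

**Corollary 5.3.1.** *For every elliptic regular semisimple $\gamma$,*
$$\sum_i(-1)^i\dim H^i(X_\gamma^{\le\lambda},\mathcal S_\lambda)^{T_\gamma(F)}=\lim_{v\to1}\frac{\operatorname{tr}(z_\lambda T_{a_1}^{-1}\cdots T_{a_d}^{-1}T_\omega)}{(v^{-1}-v)^{\operatorname{rk}G}}.$$

*Proof.* The complex on the right of (5.1) is a stalk of a complex of mixed Hodge modules. By [Ga], the class of that complex in the Hecke algebra is $z_\lambda T_{a_1}^{-1}\cdots T_{a_d}^{-1}T_\omega$, up to a power of $v$. So, up to a power of $v$, the numerator is the weight polynomial of the stalk.

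Passing to $T$-equivariant cohomology divides this polynomial by $(1-v^2)^{\operatorname{rk}G}$. By (5.1), that cohomology is the finite-dimensional space $H^*(X,\mathcal S_\lambda)^\Gamma$. Setting $v=1$ gives its Euler characteristic. ∎

For example, take $G=\mathrm{SL}_2$, $\gamma=\exp\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$ and $\lambda=k\alpha^\vee$. Then $\beta$ is a single generator, and the limit is $k+1$. Directly, $X_\gamma^{\le\lambda}$ is a Schubert variety with $k+1$ cells.

### 5.4. Non-compact elements

Both sides of Theorem A make sense for every regular semisimple $\gamma$, although $\beta$ need not be positive.

**Conjecture 5.4.1.** Theorem A holds without the compactness assumption.

As a check, take $\gamma=t^\mu$ with $\mu$ regular dominant. Then $\Delta_\beta$ is conjugate to a Wakimoto sheaf, and $\mathbf H^0_\gamma=H^0(\widetilde{\mathcal N},\mathcal O(-w_0\mu))$, where $w_0$ is the longest element of $W$. So $(V_\lambda\otimes\mathbf H^0_\gamma)^{\hat G}$ has the dimension of the $\mu$-weight space of $V_\lambda$. This agrees with Chi's theorem for split elements. Our proof does not cover such elements, because the term $\mu\,t\log t$ in $f$ violates (S2).
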